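\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\def\F{\mathbb F}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\one{\mathbf 1}
\def\Tr{\operatorname{Tr}}
\def\rank{\operatorname{rank}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\LP{\mathrm{LP}}
\def\wh{\widehat}
\def\pf{\noindent{\bf Proof: }}
\def\finito{\hspace*{\fill}$\blacksquare$\medskip}

\begin{document}
\title{On the covering radius of linear codes beyond Tiet\"av\"ainen's bound,
and the exact value of Delsarte's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tiet\"av\"ainen's bound of 1990 says that a binary linear code of relative dual
distance $\delta$ has relative covering radius at most
$\frac12-\frac12\sqrt{\delta(2-\delta)}+o(1)$. For small $\delta$ it has remained
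the best known bound. We improve it for every $0<\delta<\frac12$. The new bound
$\rho^*(\delta)$ is given by elliptic integrals and is at most
$\min\{\frac12-\sqrt{\delta/2},\,\frac12(1-2\delta)^2\}$. We show that $\rho^*$ is
the exact optimum of the linear programming relaxation of the problem. We also
improve Tiet\"av\"ainen's bound for sublinear dual distances, down to order
$\sqrt{n\log n}$. The same proof determines the asymptotic value of Delsarte's
linear programming bound on the rate of binary codes at every relative distance.
The upper bounds come from the ground state of the transverse-field Ising chain,
and the matching lower bounds from the maximum principle in a slit disk.
\end{abstract}

\section{Introduction}

Let $C\subset\F_2^n$ be a linear code. Its {\em covering radius} $R$ is the largest
Hamming distance from a point of $\F_2^n$ to $C$, and its {\em dual distance} $d$
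is the minimum distance of $C^\perp$. A large dual distance forces a small covering
radius. To state the classical result, let $\lambda_t$ be the largest eigenvalue of
the subgraph of the $n$-cube induced on a Hamming ball of radius $t$. Equivalently,
$(n-\lambda_t)/2$ is the smallest zero of the Krawtchouk polynomial of degree $t+1$.

\begin{theorem}[Tiet\"av\"ainen \cite{T90,T91}]\label{tiet}
{\bf (Covering radius and dual distance)}
If $d$ is even, then $n-2R\ge\lambda_{d/2-1}$. If $d\ge\delta n$, where
$0<\delta<\frac12$ is fixed, then
$R/n\le\frac12-\frac12\sqrt{\delta(2-\delta)}+o(1)$.
\end{theorem}

A series of papers, including \cite{SS93,LT96,LL99,AHLL99,AB02}, improved this bound
when $\delta$ is not too small. As Bazzi \cite{Baz17} records, they left it standing
for small $\delta$ and for $d=o(n)$. Theorem~\ref{tiet} uses only that the uniform
distribution on $C$ is $(d-1)$-wise independent. Bazzi proved that, for such
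distributions, its bound on $n-2R$ is tight up to a constant factor when
$d\le n^{1/3}/\log^2n$, and he asked what happens for linear codes.

We show that linearity gives a better bound for every $\delta$, and we find exactly
how much linear programming can extract from it. For $0\le h\le1$, let
\[
\alpha(h)=\frac2\pi\int_0^{\pi/2}\sqrt{1-h^2\sin^2t}\,dt,\qquad
\beta(h)=\frac2\pi\int_0^{\pi/2}\frac{h\cos^2t}{\sqrt{1-h^2\sin^2t}}\,dt,
\]
and put $\delta_0=(1-\alpha)/2$ and $\delta_1=(1-\beta)/2$. As $h$ goes from $0$ to
$1$, $\delta_0$ increases from $0$ to $\delta_c:=\frac12-\frac1\pi$, and $\delta_1$
decreases from $\frac12$ to $\delta_c$. Hence
\[
\rho^*(\delta_0(h))=\delta_1(h),\qquad \rho^*(\delta_1(h))=\delta_0(h)
\]
defines a continuous decreasing involution $\rho^*$ of $[0,\frac12]$.

\begin{theorem}\label{cover}{\bf (Upper bound on the covering radius)}
Fix $0<\delta<\frac12$. Every binary linear code of length $n$ and dual distance at
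least $\delta n$ has covering radius at most $(\rho^*(\delta)+o(1))n$. Moreover,
\begin{equation}\label{simple}
\rho^*(\delta)\le\min\Big\{\frac12-\sqrt{\frac\delta2},\ \frac{(1-2\delta)^2}2\Big\}
<\frac12-\frac12\sqrt{\delta(2-\delta)}.
\end{equation}
\end{theorem}

Some rounded values are as follows.
\begin{center}
\begin{tabular}{l|ccccc}
$\delta$ & 0.05&0.1&0.2&0.3&0.4\\ \hline
Theorem \ref{tiet} & 0.344&0.282&0.200&0.143&0.100\\
Theorem \ref{cover}& 0.340&0.270&0.164&0.077&0.020
\end{tabular}
\end{center}
The method also reaches into the regime $d=o(n)$. The next bound is stronger than
Theorem~\ref{tiet} once $d$ exceeds a constant multiple of $\sqrt{n\log n}$.

\begin{theorem}\label{sub}{\bf (Sublinear dual distance)}
There is an absolute constant $c$ such that every binary linear code with dual
distance $\sqrt n\le d\le n/2$ satisfies
\[
n-2R\ge\Big(1+\frac d{4n}-\frac{c\log n}d\Big)\lambda_{\lfloor d/2\rfloor}.
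\]
\end{theorem}

We now describe the relaxation for which $\rho^*$ is optimal. Write
$\wh f(y)=\sum_xf(x)(-1)^{\langle x,y\rangle}$, and let $|x|$ be the Hamming weight.

\begin{definition}
A {\em formal code of distance $d$} is a function $\gamma:\F_2^n\to\R$ such that
$\gamma\ge0$, $\wh\gamma\ge0$, $\gamma(0)=1$, and $\gamma(x)=0$ for $0<|x|<d$. Its
{\em size} is $\sum_x\gamma(x)$, and $\LP(n,d)$ is the largest possible size. A
probability distribution $\mu$ on $\F_2^n$ is {\em dominated} by $\gamma$ if
$|\wh\mu|\le\gamma$ pointwise.
\end{definition}

The uniform distribution on any coset of $C$ is dominated by the indicator of
$C^\perp$. Thus domination adds to $(d-1)$-wise independence the requirement that
the remaining Fourier coefficients be bounded by a solution of Delsarte's
inequalities. The covering radius of a distribution means that of its support.

\begin{theorem}\label{tight}{\bf (Optimality for linear programming)}
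Fix $0<\delta<\frac12$. The largest covering radius of a distribution dominated by a
formal code of distance $\lceil\delta n\rceil$ is $(\rho^*(\delta)+o(1))n$.
\end{theorem}

The number $\LP(n,d)$ is Delsarte's upper bound \cite{Del73} on the size of a binary
code, linear or not, of minimum distance $d$. Our proof determines its exponent. Let
\[
\sigma(h)=\frac1{\log2}\int_0^h I(u)\,\delta_0'(u)\,du,\qquad\mbox{where}\quad
I(u)=\int_0^\infty\frac{dt}{\sqrt{(t^2+1)(t^2+u^2)}},
\]
and define $r^*(\delta_0(h))=1-\sigma(h)$ and $r^*(\delta_1(h))=\sigma(h)$. We will see
that $\sigma(1)=\frac12$. So $r^*$ is well defined and continuous, and
\begin{equation}\label{sumone}
r^*(\delta)+r^*(\rho^*(\delta))=1.
\end{equation}

\begin{theorem}\label{rate}{\bf (Exact value of Delsarte's bound)}
For every $0<\delta<\frac12$,
\[
\lim_{n\to\infty}\frac1n\log_2\LP(n,\lceil\delta n\rceil)=r^*(\delta).
\]
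In particular, binary codes of relative distance $\delta$ have rate at most
$r^*(\delta)+o(1)$.
\end{theorem}

The classical upper bounds on this exponent are due to McEliece, Rodemich, Rumsey and
Welch \cite{MRRW77}; lower bounds appear in \cite{Sam01,NS05}. The upper bounds were
improved in 2026 by OpenAI \cite[Chapter 2]{OAI26}, by Alrabiah and Guruswami
\cite{AG26}, and by Gay, Jeronimo and Liu \cite{GJL26}; see also Barg \cite{Bar26}.
The case $\delta=\delta_c$ of Theorem~\ref{rate}, where the rate is $\frac12$, is due
to Salmon \cite{Sal26}. We do not know of an earlier determination at any other
$\delta\in(0,\frac12)$.

Several ingredients have precedents. Bounding a covering radius through estimates of
the dual weight distribution is the approach of \cite{AHLL99,AB02}. Our kernels
generalize the eigenfunctions of Friedman and Tillich \cite{FT05} and of Navon and
Samorodnitsky \cite{NS09}. Lemma~\ref{ker}, which builds kernels from matrices, is a
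version of the constructions in \cite{OAI26,AG26,GJL26}. The use of an $\ell_1$ mass
estimate to limit a linear program comes from \cite[Chapter 1]{OAI26} and, for the
cube at the self-dual point, from \cite{Sal26}. What we add is the passage from two
kernels to a covering radius, the use of the Ising chain to produce two kernels of
complementary sizes, and the potential that matches them along the whole curve.

\section{Paper outline}

Section~\ref{prel} fixes notation. Section~\ref{tech} reduces all the upper bounds to
the existence of certain kernels, which we construct in Sections~\ref{mat}
and~\ref{ising}. Section~\ref{pot} develops the tools for the lower bounds.
Section~\ref{together} proves the four theorems, and Section~\ref{conc} lists what
remains open.

\section{Preliminaries}\label{prel}

\subsection{Terminology}
Logarithms without a subscript are natural. A function on $\F_2^n$ is {\em radial} if
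it depends only on the weight. We write $\sum f$ for $\sum_xf(x)$, $\|f\|_1$ for
$\sum|f|$, and $\one_0$ for the indicator of $0$. Convolution is
$(f*g)(x)=\sum_yf(y)g(x+y)$. The adjacency operator of the cube is
$(Af)(x)=\sum_{i=1}^nf(x+e_i)$.

For a matrix $T$, let $\|T\|$ be its Frobenius norm and $|T|=(T^*T)^{1/2}$. For a
positive semidefinite matrix $W$, let $S(W)=-\Tr W\log_2W$. Splitting Hermitian
matrices $X,Y$ into positive and negative parts gives
\begin{equation}\label{abs}
\Tr XY\le\Tr|X||Y|.
\end{equation}
Let $T,T'$ be real matrices of the same shape. Applying (\ref{abs}) to
$\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ and its analogue for $T'$
gives the inequality of Araki and Yamagami \cite{AY81}:
\begin{equation}\label{refl}
2\Tr T^*T'\le\Tr|T||T'|+\Tr|T^*||T'^*|.
\end{equation}

\subsection{Fourier transform preliminaries}
We have $\wh{\wh f}=2^nf$, $\ \sum f\,\wh g=\sum\wh f\,g$, and
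$\wh{Af}(y)=(n-2|y|)\wh f(y)$. Call $f$ {\em positive definite} if $\wh f\ge0$. Such a
function has a nonnegative sum and attains its maximum at $0$. Products and
convolutions of positive definite functions are positive definite. The functions
$n-2|x|$ and $\theta^{|x|}$, for $0<\theta\le1$, are positive definite.

\subsection{Three facts about $\alpha$ and $\beta$}
Let $\E(h)=\frac1\pi\int_0^\pi|1+he^{i\theta}|\,d\theta$.

\begin{lemma}\label{calc}
Let $0<h<1$.
\begin{itemize}
\item[a)] $\beta(h)=\E'(h)$ and $\alpha(h)=\E(h)-h\E'(h)$. Hence
$2\delta_0'(h)=-\alpha'(h)=h\beta'(h)$.
\item[b)] For $0<y\le1$,
$\displaystyle\int_0^y\frac{y\,\delta_0'(u)\,du}{\sqrt{y^2-u^2}}=\frac{1-\sqrt{1-y^2}}2$.
\item[c)] For $0\le y\le h$,
$\displaystyle\int_y^h\frac{\delta_0'(u)\,du}{\sqrt{u^2-y^2}}\le\frac{\beta(h)}2$.
\end{itemize}
\end{lemma}
\pf (a) Let $\phi=\arg(1+he^{i\theta})$ and $t=\theta-\phi=\arg(h+e^{i\theta})$. Then
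$\E'=\frac1\pi\int_0^\pi\cos t\,d\theta$ and
$\E-h\E'=\frac1\pi\int_0^\pi\cos\phi\,d\theta$. As $\sin\phi=h\sin t$, the substitution
$\theta=t+\arcsin(h\sin t)$, $0\le t\le\pi$, gives both identities.

(b) Write $1-\sqrt{1-x}=\sum_{m\ge1}c_mx^m$, where $c_m>0$, and let
$w_j=\int_0^{\pi/2}\sin^jt\,dt$. Then $\delta_0(u)=\frac1\pi\sum c_mw_{2m}u^{2m}$, so
the integral is $\frac1\pi\sum 2m\,w_{2m}w_{2m-1}c_my^{2m}$. Wallis's identity
$2m\,w_{2m}w_{2m-1}=\pi/2$ finishes the computation.

(c) We have $\delta_0'(u)=\frac1\pi\int_0^{\pi/2}u\sin^2t\,(1-u^2\sin^2t)^{-1/2}dt$.
Integrating first in $u$ gives
\[
\int_y^1\frac{\delta_0'(u)\,du}{\sqrt{u^2-y^2}}
=\frac1\pi\int_0^{\pi/2}\sin t\,\arctan\big(\sqrt{1-y^2}\,\tan t\big)\,dt,
\]
which decreases in $y$. The part of the integral over $[h,1]$ increases in
$y\in[0,h]$. So the part over $[y,h]$ is largest at $y=0$, where it equals
$\beta(h)/2$ by (a). \finito

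\section{Proof technique}\label{tech}

\begin{definition}
A {\em $(\lambda,M)$-kernel} is a radial function $K$ on $\F_2^n$ such that
\[
K\ge0,\qquad\wh K\ge0,\qquad K(0)=1,\qquad AK\ge\lambda K,\qquad \textstyle\sum K\le M.
\]
\end{definition}
Summing the fourth condition shows that $\lambda\le n$. One kernel bounds the size of
a code, by a standard argument.

\begin{lemma}\label{one}{\bf (One kernel)}
Let $\gamma$ be a formal code of distance $d\le n/2$, and let $K$ be a
$(\lambda,M)$-kernel with $\lambda\ge n-2d+1$. Then
$\sum\gamma\le\sum\gamma\wh K\le nM$.
\end{lemma}
\pf First, $\sum\gamma\wh K=\sum\wh\gamma K\ge\wh\gamma(0)=\sum\gamma$. Next,
\[
0\le\sum\wh\gamma\,(AK-\lambda K)=\sum_x\gamma(x)(n-2|x|-\lambda)\wh K(x)
\le(n-\lambda)\wh K(0)-\sum_{x\ne0}\gamma(x)\wh K(x).
\]
Since $\lambda\ge1$ and $\wh K(0)\le M$, the second inequality follows. \finito

Two kernels whose sizes multiply to about $2^n$ bound the covering radius. One shows
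that the dual code is sparse on spheres, and the other serves as a test function.

\begin{lemma}\label{two}{\bf (Two kernels)}
Let $\mu$ be dominated by a formal code $\gamma$ of distance $d$, where
$2\le d\le n/2$. Let $K'$ be a $(\lambda',M')$-kernel with $\lambda'\ge n-2d+1$, and
let $K$ be a $(\lambda,M)$-kernel with $\lambda\ge0$. Suppose that $MM'\le2^n\Lambda$,
where $\Lambda\ge1$. Then the covering radius $R$ of $\mu$ satisfies
\[
n-2R>\theta\lambda-1,\qquad\mbox{where }\ \theta=(n^8\Lambda)^{-1/(d-1)}.
\]
\end{lemma}
\pf Every translate of $\mu$ is dominated by $\gamma$. So it suffices to find $y$ in
the support of $\mu$ with $n-2|y|>\theta\lambda-1$.

{\em Step 1: $\gamma$ is sparse on spheres.}
The function $\nu=2^{-n}\wh{K'}$ is a radial probability distribution. The convolution
$\gamma*\nu$ is positive definite, so Lemma~\ref{one} gives
\begin{equation}\label{conv}
(\gamma*\nu)(x)\le(\gamma*\nu)(0)\le nM'2^{-n}\qquad\mbox{for all }x.
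\end{equation}
Also $\sum_x(n-2|x|)\nu(x)=(AK')(0)\ge\lambda'$, so the mean weight under $\nu$ is at
most $d-\frac12$. By Markov's inequality, weights below $d$ have probability at least
$\frac1{2d}$. Let $s_j$ be the uniform distribution on the sphere of radius $j$. It
follows that $\nu\ge n^{-2}s_{j_0}$ for some $j_0<d$.

Fix an integer $j$ with $d\le j\le n/2$. Let $b_p$ be the law of $n$ independent bits
of mean $p$, and choose $p$ so that the mean weight under $s_{j_0}*b_p$ is $j$. This
weight is a sum of independent Bernoulli variables. When such a sum has an integer
mean, the mean is a most likely value \cite{Dar64}. Hence $s_{j_0}*b_p\ge s_j/(n+1)$,
and (\ref{conv}) gives
\begin{equation}\label{sparse}
\sum\gamma s_j\le n^2(n+1)\,(\gamma*\nu*b_p)(0)\le2n^4M'2^{-n}.
\end{equation}

{\em Step 2: $\sum\gamma K$ is small.}
Since $K$ is radial, (\ref{sparse}) implies
\[
\sum_{|x|\le n/2}\gamma(x)K(x)\le1+2n^4MM'2^{-n}\le3n^4\Lambda.
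\]
The function $\gamma(x)K(x)(n-2|x|)$ is positive definite, so its sum is nonnegative.
Thus the sum of $\gamma K$ over $|x|>n/2$ is at most $n$ times its sum over
$|x|\le n/2$. Therefore
\begin{equation}\label{small}
\sum\gamma K\le6n^5\Lambda,\qquad
\sum\gamma\,AK=\sum_i(\gamma*K)(e_i)\le n(\gamma*K)(0)\le6n^6\Lambda.
\end{equation}

{\em Step 3: the test function.}
Let $K_\theta(x)=\theta^{|x|}K(x)$ and $g=AK_\theta-(\theta\lambda-1)K_\theta$. Then
$g(0)\ge1$ and $|g(x)|\le\theta^{|x|-1}(AK+nK)(x)$. By (\ref{small}), and since $n\ge4$,
\[
\sum\mu\,\wh g=\sum\wh\mu\,g\ge1-\sum_{|x|\ge d}\gamma(x)|g(x)|
\ge1-12n^6\Lambda\theta^{d-1}>0.
\]
So $\wh g(y)>0$ for some $y$ in the support of $\mu$. But
$\wh g(y)=(n-2|y|-\theta\lambda+1)\wh{K_\theta}(y)$, and $\wh{K_\theta}\ge0$. \finito

The next two sections prove the following statement, which is the main technical
result behind the upper bounds.

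\begin{theorem}\label{main}{\bf (Complementary kernels)}
Let $\delta,\rho\in(0,\frac12)$ satisfy $\rho>\rho^*(\delta)$, and let $\eta>0$. For
all large $n$, there are a $((1-2\delta)n+1,M')$-kernel and a
$((1-2\rho)n+1,M)$-kernel with $MM'\le2^{(1+\eta)n}$.
\end{theorem}

We will not compute $M$ or $M'$ separately. Their product is controlled by an exact
cancellation of entropies.

\section{Kernels from pairs of matrices}\label{mat}

A {\em pair} $B=(B_0,B_1)$ consists of two positive semidefinite $m\times m$ matrices
with $\|B_0\|^2+\|B_1\|^2=1$. Its {\em overlap} and {\em entropy} are
\[
\omega(B)=2\Tr B_0B_1\ge0,\qquad H(B)=S(B_0^2)+S(B_1^2)-S(B_0^2+B_1^2).
\]
The direct sum of $N$ pairs, scaled by $N^{-1/2}$, is a pair. Its overlap and entropy
are the averages of those of the summands.

\begin{lemma}\label{ker}
Let $B$ be a pair and $\eta>0$. For all large $n$, there is an
$((\omega(B)-\eta)n,\,2^{(H(B)+3\eta)n})$-kernel.
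\end{lemma}
\pf For $x\in\F_2^n$, let $B_x=B_{x_1}\otimes\cdots\otimes B_{x_n}$. The symmetric
group $G$ acts on $(\mathbb C^m)^{\otimes n}$ by permuting the factors, and
$B_{gx}=gB_xg^{-1}$. Let $G_x$ be the stabilizer of $x$; thus $G_0=G$. The group $G_x$
has at most $L=(n+1)^{2m^2}$ orbits on pairs of standard basis tensors, so its
commutant has dimension at most $L$. Hence the space is a sum of at most $L$
irreducible representations of $G_x$.

{\em Typical subspaces.}
Put $S_1=S(B_0^2)+S(B_1^2)$ and $S_0=S(B_0^2+B_1^2)$. Let $\Pi_x$ project onto the sum
of all irreducible $G_x$-subspaces of dimension at most
$2^{(S_1+\eta)n}/\binom n{|x|}$. Let $\Pi$ project onto the sum of all irreducible
$G$-subspaces of dimension at least $2^{(S_0-\eta)n}$. These projections come from
central elements of the group algebras of $G_x$ and $G$ respectively, so they commute.
We have
\begin{equation}\label{ranks}
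\sum_x\rank\Pi_x\le(n+1)L\,2^{(S_1+\eta)n},\qquad\rank(1-\Pi)\le L\,2^{(S_0-\eta)n}.
\end{equation}

The eigenvalues of all the $B_x^2$ together form the $n$-th power of a distribution of
entropy $S_1$. By the law of large numbers, the eigenvalues $p\ge2^{-(S_1+\eta)n}$
carry mass $1-o(1)$. The eigenspace of $B_x^2$ for such a $p$ is $G_x$-invariant and
has dimension at most $1/(p\binom n{|x|})$, so it lies in the range of $\Pi_x$. Thus
$\sum_x\Tr B_x^2(1-\Pi_x)=o(1)$.

Likewise, all but $o(1)$ of the trace of $\sum_xB_x^2=(B_0^2+B_1^2)^{\otimes n}$ comes
from eigenvalues at most $2^{-(S_0-\eta/2)n}$. By (\ref{ranks}),
$\sum_x\Tr B_x^2(1-\Pi)=o(1)$. So the projections $\Theta_x=\Pi\,\Pi_x$ satisfy
\begin{equation}\label{close}
\sum_x\|B_x-\Theta_xB_x\Theta_x\|^2\le4\sum_x\Tr B_x^2(1-\Theta_x)=o(1).
\end{equation}

{\em A matrix-valued eigenfunction.}
Give Hermitian-matrix-valued functions on $\F_2^n$ the inner product
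$\langle\Phi,\Phi'\rangle=\sum_x\Tr\Phi(x)\Phi'(x)$. The operator $A$ acts on them with
norm $n$. Let $\mathcal V$ be the subspace defined by
\[
\Phi(x)=\Theta_x\Phi(x)\Theta_x,\qquad\Phi(gx)=g\Phi(x)g^{-1}\quad(g\in G).
\]
Let $\Phi$ maximize $\langle\Phi,A\Phi\rangle$ over unit vectors of $\mathcal V$, and
call the maximum $\lambda$. The unit vector $x\mapsto B_x$ gives this form the value
$n\omega(B)$. By (\ref{close}) it is within $o(1)$ of $\mathcal V$, so
$\lambda\ge(\omega(B)-\eta)n$ for large $n$. By (\ref{abs}) we may replace each
$\Phi(x)$ by $|\Phi(x)|$, and so assume that $\Phi(x)\succeq0$.

Maximality gives $\Theta_x(A\Phi)(x)\Theta_x=\lambda\Phi(x)$. The matrix $(A\Phi)(x)$
is positive semidefinite and is supported on the range of $\Pi$. It commutes with
$G_x$, hence with $\Pi_x$, hence with $\Theta_x$. Therefore
\begin{equation}\label{op}
(A\Phi)(x)\succeq\lambda\Phi(x).
\end{equation}

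{\em The kernel.}
Let $K(y)=\sum_x\Tr\Phi(x)\Phi(x+y)$. This function is radial and nonnegative,
$K(0)=1$, and $\wh K(z)=\|\sum_x(-1)^{\langle x,z\rangle}\Phi(x)\|^2\ge0$. By
(\ref{op}), $AK\ge\lambda K$.

Finally, $\sum K=\Tr W^2$, where $W=\sum_x\Phi(x)\succeq0$. As $W$ commutes with $G$
and is supported on the range of $\Pi$, each of its nonzero eigenvalues has
multiplicity at least $2^{(S_0-\eta)n}$. By Cauchy--Schwarz and (\ref{ranks}),
\[
\Tr W^2\le2^{-(S_0-\eta)n}(\Tr W)^2\le2^{-(S_0-\eta)n}\sum_x\rank\Pi_x
\le2^{(H(B)+3\eta)n}
\]
for large $n$. \finito

\section{Pairs from the Ising chain}\label{ising}

On real functions on $\{0,1\}^N$, let $X_j$ flip the $j$-th argument and let $Z_j$
multiply by $(-1)^{z_j}$, where $z_j$ is that argument. Here $N$ is an auxiliary
constant, unrelated to $n$. We need one classical formula.

\begin{theorem}[Pfeuty \cite{Pfe70}]\label{pfe}
{\bf (Energy of the transverse-field Ising chain)}
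For $h>0$, let $\E_N(h)$ be the largest eigenvalue of
$\sum_{j=1}^{N-1}Z_jZ_{j+1}+h\sum_{j=1}^NX_j$. Then $\E_N(h)/N\to\E(h)$ as
$N\to\infty$.
\end{theorem}

\begin{lemma}\label{pairs}
For $0<h<1$ and $\eta>0$, there are pairs $B,B'$ such that
\[
\omega(B)\ge\beta(h)-\eta,\qquad\omega(B')\ge\alpha(h)-\eta,\qquad H(B)+H(B')=1.
\]
\end{lemma}
\pf By the Perron--Frobenius theorem, there is a unique positive unit eigenvector
$\psi$ for $\E_N(h)$. By uniqueness, it is invariant under reversing the order of its
arguments. Write $\langle O\rangle$ for $\langle\psi,O\psi\rangle$. The function $\E_N$
is convex, and $\sum_j\langle X_j\rangle$ is a subgradient of it at $h$. Since $\E$ is
differentiable, Theorem~\ref{pfe} and Lemma~\ref{calc}(a) give
\begin{equation}\label{limits}
\frac1N\sum_{j=1}^N\langle X_j\rangle\to\beta(h),\qquad
\frac1N\sum_{j=1}^{N-1}\langle Z_jZ_{j+1}\rangle\to\alpha(h).
\end{equation}

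Fix $1\le j\le N$. Write $\psi$ as a matrix $T$, with rows indexed by the first $j$
arguments and columns by the others. Let $T_0$ and $T_1$ be the submatrices formed by
the rows with $z_j=0$ and with $z_j=1$. Put $W=|T^*|$, and define two pairs
\[
B^j=(|T_0|,\,|T_1|),\qquad B'^j=2^{-1/2}(W,\,Z_jWZ_j).
\]

{\em Entropies.}
We have $|T_0|^2+|T_1|^2=T^*T$ and
$\frac12(W^2+Z_jW^2Z_j)=T_0T_0^*\oplus T_1T_1^*$. Hence
\begin{align*}
H(B^j)&=S(T_0^*T_0)+S(T_1^*T_1)-S(T^*T),\\
H(B'^j)&=1+S(TT^*)-S(T_0T_0^*)-S(T_1T_1^*).
\end{align*}
A matrix and its transpose have the same nonzero singular values, so
$H(B^j)+H(B'^j)=1$.

{\em Overlaps.}
By reversal symmetry, and up to a reordering of rows and columns, $T_0^*,T_1^*$ are
the matrices $T_0,T_1$ for the index $N+1-j$. So (\ref{refl}) gives
\[
\langle X_j\rangle=2\Tr T_0^*T_1\le\Tr|T_0||T_1|+\Tr|T_0^*||T_1^*|
=\tfrac12\big(\omega(B^j)+\omega(B^{N+1-j})\big).
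\]
For $j<N$, the matrix $T^*$ is in the same way the matrix $T$ for the index $N-j$.
Apply (\ref{refl}) with $T'=Z_jTZ_{j+1}$:
\begin{align*}
\langle Z_jZ_{j+1}\rangle=\Tr T^*T'
&\le\tfrac12\big(\Tr|T|Z_{j+1}|T|Z_{j+1}+\Tr WZ_jWZ_j\big)\\
&=\tfrac12\big(\omega(B'^{N-j})+\omega(B'^j)\big).
\end{align*}
Summing over $j$, we get $\sum_j\omega(B^j)\ge\sum_j\langle X_j\rangle$ and
$\sum_j\omega(B'^j)\ge\sum_{j<N}\langle Z_jZ_{j+1}\rangle$. Let $B$ and $B'$ be the
scaled direct sums of the $B^j$ and of the $B'^j$. By (\ref{limits}), they have the
required properties when $N$ is large. \finito

\noindent{\bf Proof of Theorem \ref{main}: }
Choose $0<\delta^*<\delta$ with $\delta^*\ne\delta_c$ and $\rho^*(\delta^*)<\rho$. Then
$\{1-2\delta^*,\,1-2\rho^*(\delta^*)\}=\{\alpha(h),\beta(h)\}$ for some $0<h<1$.
Lemma~\ref{pairs} gives two pairs whose entropies sum to $1$ and whose overlaps exceed
$1-2\delta$ and $1-2\rho$ respectively. Apply Lemma~\ref{ker} to both, with a
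sufficiently small error parameter. \finito

\section{Potential theory machinery}\label{pot}

\subsection{A harmonic function in a slit disk}
Fix $0<h<1$, and let $\Omega=\{w\in\mathbb C:|w|<1,\ \Re w>0\}$. The map
$\zeta=2w/(1-w^2)$ takes $\Omega$ conformally onto the half-plane $\Re\zeta>0$. It takes
the vertical diameter to $[-i,i]$ and the semicircle to the rest of the imaginary axis.
Using the principal square root, define
\[
J(\zeta)=\int_0^h\frac{\delta_0'(u)\,du}{\sqrt{\zeta^2+u^2}}.
\]
Superpositions of this kind are familiar from equilibrium problems with an external
field \cite{BR99}. On $[0,h]$ we have $0\le\delta_0'(u)=O(u)$, so the integrand is
$O(|u-|\zeta||^{-1/2})$ and is uniformly integrable. Hence $J$ extends continuously to
$\Re\zeta\ge0$. Also $\zeta J(\zeta)\to\delta_0(h)$ as $\zeta\to\infty$. For $\zeta=iy$
with $y>0$,
\begin{equation}\label{bdry}
\Re J=\int_{\min(y,h)}^h\frac{\delta_0'(u)\,du}{\sqrt{u^2-y^2}},\qquad
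\Re(\zeta J)=\int_0^{\min(y,h)}\frac{y\,\delta_0'(u)\,du}{\sqrt{y^2-u^2}},\qquad
\Im(\zeta J)=y\Re J.
\end{equation}

Define $F$ on $\Omega$ by $wF'(w)=\zeta J(\zeta)$ and $F(0)=0$, and let $U=\Re F$. The
derivative $F'$ is continuous on $\overline\Omega$, and $U(\bar w)=U(w)$. Let
$v_h\in(0,1)$ solve $2v_h/(1+v_h^2)=h$. We call the segment $[-iv_h,iv_h]$ the
{\em slit}.

\begin{lemma}\label{harm}
The function $U$ has the following properties.
\begin{itemize}
\item[a)] On the semicircle, $U=\sigma(h)\log2$, and the outward radial derivative of
$U$ is at least $\delta_0(h)$.
\item[b)] For $|v|\le1$, $U(iv)\le\frac12\log(1+v^2)$, with equality on the slit.
\item[c)] Extended by $U(-\bar w)=U(w)$, the function $U$ is continuous on the closed
unit disk and harmonic in the open disk minus the slit.
\item[d)] For $z\in\overline\Omega$, put $w=\frac{1-z}{1+z}\in\overline\Omega$ and
$V(z)=U(w)-\log|1+w|$. On the semicircle $|z|=1$, we have $V\le0$, and the outward
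radial derivative of $V$ is at least $\delta_1(h)$.
\end{itemize}
Moreover, $\sigma(1)=\frac12$.
\end{lemma}
\pf By symmetry, we need only consider $\Im w\ge0$.

(a) On the semicircle, $\zeta=iy$ with $y\ge1>h$. By (\ref{bdry}), $wF'(w)$ is real
there and at least $\delta_0(h)$. So $U$ is constant on the semicircle and has the
stated derivative. Since $dw/w=d\zeta/(\zeta\sqrt{1+\zeta^2})$, the constant is
\[
U(1)=\int_0^\infty\frac{J(\zeta)\,d\zeta}{\sqrt{1+\zeta^2}}=\sigma(h)\log2.
\]

(b) At $w=iv$, we have $\zeta=iy$ with $y=2v/(1+v^2)$. By (\ref{bdry}) and
Lemma~\ref{calc}(b),
\[
0\le v\frac d{dv}U(iv)=\Re(\zeta J)\le\frac{1-\sqrt{1-y^2}}2=\frac{v^2}{1+v^2},
\]
and the second inequality is an equality when $v\le v_h$. Integration gives (b). It
also gives $\frac12\log(1+v_h^2)\le U(i)\le\frac12\log2$. As $U(i)=\sigma(h)\log2$,
letting $h\to1$ proves that $\sigma(1)=\frac12$.

(c) For $v>v_h$, (\ref{bdry}) shows that $\Re F'(iv)=0$. So the normal derivative of $U$
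vanishes there, and the reflection principle applies.

(d) The semicircle $|z|=1$ corresponds to the diameter $w=iv$, so $V\le0$ by (b). Since
$z\,dw/dz=-(1-w^2)/2$, the radial derivative is
\[
\Re\Big(\frac{1-w}2-J(\zeta)\Big)=\frac12-\Re J(iy)\ge\frac{1-\beta(h)}2,
\]
by (\ref{bdry}) and Lemma~\ref{calc}(c). \finito

\subsection{Mass in small balls and interpolation}
In this subsection, fix $\delta^*\in(0,\frac12)$ with $\delta^*\ne\delta_c$, and fix
$0<\delta<\delta^*$ and $0<\rho<\rho^*(\delta^*)$. Put $M=2^{(1-r^*(\delta^*))n}$.

\begin{lemma}\label{mass}{\bf (Mass in small balls)}
Uniformly over radial functions $f:\F_2^n\to\R$,
\[
M^{-1}\sum_{|x|\le\delta n}|f(x)|+2^{-n}\sum_{|y|\le\rho n}|\wh f(y)|
\le o(1)\cdot\big(M^{-1}\|f\|_1+2^{-n}\|\wh f\|_1\big).
\]
\end{lemma}
\pf By (\ref{sumone}), the statement is unchanged if we replace
$(f,\delta,\rho,\delta^*,M)$ by $(\wh f,\rho,\delta,\rho^*(\delta^*),2^n/M)$. So assume
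that $\delta^*=\delta_0(h)$ with $0<h<1$. Then $M=2^{\sigma(h)n}$ and
$\rho<\delta_1(h)$. Scale $f$ so that the bracket on the right equals $1$. Let
\[
Q(w)=\sum_xf(x)w^{|x|},\qquad P(z)=2^{-n}\sum_y\wh f(y)z^{|y|}.
\]
The MacWilliams identity reads $Q(w)=(1+w)^nP\big(\frac{1-w}{1+w}\big)$. On the unit
circle, $|Q|\le M$ and $|P|\le1$. The latter bound gives $|Q(iv)|\le(1+v^2)^{n/2}$ for
real $v$.

By Lemma~\ref{harm}(a,b), $\log|Q|\le nU$ on the unit circle and on the slit. By
Lemma~\ref{harm}(c) and the maximum principle, this holds on the whole disk.
Consequently $\log|P(z)|\le nV(z)$ on $\overline\Omega$. Translating $f$ by the all-ones
vector preserves both norms and turns $P(z)$ into $P(-z)$. So $\log|P(-z)|\le nV(z)$ on
$\overline\Omega$ as well.

Choose $\delta<\delta'<\delta_0(h)$ and $\rho<\rho'<\delta_1(h)$. The gradients of $U$ and
$V$ are continuous on $\overline\Omega$. By Lemma~\ref{harm}(a,d), there is a $q<1$,
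independent of $n$ and $f$, such that $|Q|\le Mq^{\delta'n}$ and $|P|\le q^{\rho'n}$ on
the circle of radius $q$. Since $f$ is radial, Cauchy's estimates give
\[
M^{-1}\sum_{|x|=j}|f(x)|\le q^{\delta'n-j},\qquad
2^{-n}\sum_{|y|=j}|\wh f(y)|\le q^{\rho'n-j}.
\]
The sums of these bounds over $j\le\delta n$ and over $j\le\rho n$, respectively, tend
to $0$. \finito

\begin{corollary}\label{interp}{\bf (Interpolation)}
Let $n$ be large and $u_0,v_0\in[-1,1]$. There are radial functions $u,v$ with
$u=M2^{-n}\wh v$ such that
\begin{itemize}
\item[i)] $u(x)=u_0$ for $|x|\le\delta n$, and $|u(x)|\le\frac12$ otherwise;
\item[ii)] $v(y)=v_0$ for $|y|\le\rho n$, and $|v(y)|\le\frac12$ otherwise.
\end{itemize}
\end{corollary}
\pf For radial $f$, let
$\ell(f)=u_0M^{-1}\sum_{|x|\le\delta n}f(x)-v_02^{-n}\sum_{|y|\le\rho n}\wh f(y)$. Once
the $o(1)$ in Lemma~\ref{mass} is at most $\frac13$, we have
\[
|\ell(f)|\le\frac12\Big(M^{-1}\sum_{|x|>\delta n}|f(x)|
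+2^{-n}\sum_{|y|>\rho n}|\wh f(y)|\Big).
\]
By the Hahn--Banach theorem, there are $u,v$, defined outside the respective balls and
bounded in absolute value by $\frac12$, such that
\[
\ell(f)=-M^{-1}\sum_{|x|>\delta n}u(x)f(x)+2^{-n}\sum_{|y|>\rho n}v(y)\wh f(y).
\]
Average them over spheres, and extend them by $u_0$ and $v_0$. Then
$M^{-1}\sum uf=2^{-n}\sum v\wh f=2^{-n}\sum\wh vf$ for every radial $f$, so
$u=M2^{-n}\wh v$. \finito

\section{Putting things together}\label{together}

\subsection{Lower bounds in Theorems \ref{tight} and \ref{rate}}
Let $0<\delta<\frac12$ and $0<\rho<\rho^*(\delta)$. Choose $\delta^*\ne\delta_c$ slightly
larger than $\delta$, so that $\rho<\rho^*(\delta^*)$. Let $u,v$ be given by
Corollary~\ref{interp} for $(u_0,v_0)=(-1,0)$, and let $u',v'$ be given by it for
$(u_0,v_0)=(0,-1)$. Define
\[
\gamma=\one_0+\frac{1+u}M,\qquad\mu=\frac{1+v'}{2^n}.
\]
Then
\[
\wh\gamma=1+v+\frac{2^n}M\one_0\ge0,\qquad\wh\mu=\one_0+\frac{u'}M.
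\]
So $\gamma$ is a formal code of distance $\lceil\delta n\rceil$ and size at least
$2^n/M=2^{r^*(\delta^*)n}$. The function $\mu$ is a probability distribution, and it
vanishes on the ball of radius $\rho n$ about $0$. For $|x|\le\delta n$ we have
$\wh\mu(x)=\gamma(x)$, and elsewhere $|\wh\mu|\le\frac1{2M}\le\gamma$. Thus $\mu$ is
dominated by $\gamma$ and has covering radius greater than $\rho n$. Letting
$\delta^*\to\delta$ and $\rho\to\rho^*(\delta)$ gives both lower bounds. \finito

\subsection{Upper bounds in Theorems \ref{cover}, \ref{tight} and \ref{rate}}
Let $\rho^*(\delta)<\rho<\frac12$ and $\eta>0$, and take the kernels of
Theorem~\ref{main}. Apply Lemma~\ref{two} with $d=\lceil\delta n\rceil$ and
$\Lambda=2^{\eta n}$. Every distribution dominated by a formal code of distance $d$
then satisfies
\[
1-2R/n\ge2^{-\eta/\delta}(1-2\rho)-o(1).
\]
Let $\eta\to0$ and $\rho\to\rho^*(\delta)$. This completes the proof of
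Theorem~\ref{tight}, whose upper bound contains the first assertion of
Theorem~\ref{cover}.

Applying Lemma~\ref{one} to each of the two kernels gives
\[
\LP(n,\lceil\delta n\rceil)\,\LP(n,\lceil\rho n\rceil)\le n^22^{(1+\eta)n}.
\]
By the lower bound already proved, the second factor is at least
$2^{(r^*(\rho)-o(1))n}$. Hence
\[
\limsup_{n\to\infty}\frac1n\log_2\LP(n,\lceil\delta n\rceil)\le1+\eta-r^*(\rho).
\]
By (\ref{sumone}), the right side tends to $r^*(\delta)$ as $\eta\to0$ and
$\rho\to\rho^*(\delta)$. This proves Theorem~\ref{rate}.

It remains to check (\ref{simple}). Its first inequality amounts to
$\alpha+\beta^2\ge1$ and $\alpha^2+\beta\ge1$. The definition of $\beta$ gives
$\beta(h)\ge h/2$, so by Lemma~\ref{calc}(a),
$(\alpha+\beta^2)'=(2\beta-h)\beta'\ge0$. Since $\alpha+\beta^2=1$ at $h=0$, we get
$\alpha+\beta^2\ge1$. Next,
\[
(\alpha^2+\beta)-(\alpha+\beta^2)=(\alpha-\beta)(\alpha+\beta-1)\ge0,
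\]
because $\alpha\ge\frac2\pi\ge\beta\ge\beta^2$. The second inequality of (\ref{simple})
follows from $2\delta>\delta(2-\delta)$. \finito

\subsection{Proof of Theorem \ref{sub}}
Let $s=\lfloor d/2\rfloor$, and let $t\le n/2$ be the largest integer with
$4t(n-t)\le n(2d-1)$. Then $t\ge s$ because $d^2\ge n$, and
$t(n-t)\ge n(\frac d2-\frac54)$ by maximality.

Let $p$ be the Fourier transform of the uniform distribution on the sphere of radius
$t$. Since $Ap=(n-2t)p$, Cauchy--Schwarz gives
\[
A(p^2)\ge\frac{(n-2t)^2}n\,p^2\ge(n-2d+1)p^2.
\]
By Parseval's identity, $p^2$ is thus an $(n-2d+1,\,2^n/\binom nt)$-kernel. Let
$\varphi\ge0$ be the unit Perron eigenvector of the ball of radius $t$ about $0$,
extended by zero. It is radial and satisfies $A\varphi\ge\lambda_t\varphi$. So, as in
\cite{FT05,NS09}, $\varphi*\varphi$ is a $(\lambda_t,\,n\binom nt)$-kernel.
Lemma~\ref{two}, with $\Lambda=n$, gives
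\begin{equation}\label{fin}
n-2R>n^{-9/(d-1)}\lambda_t-1.
\end{equation}

The number $\lambda_t$ is the largest eigenvalue of the symmetric tridiagonal matrix
with zero diagonal and off-diagonal entries $a_j=\sqrt{j(n-j+1)}$, $1\le j\le t$. The
sequence $a_j$ is log-concave, so $a_{j+t-s}/a_j\ge a_t/a_s$ for $1\le j\le s$.
Restricting to the last $s+1$ rows and columns shows that
\[
\frac{\lambda_t}{\lambda_s}\ge\frac{a_t}{a_s}\ge1+\frac d{4n}-O\Big(\frac1d\Big).
\]
Also $\lambda_s\ge a_s\ge d/3$ and $n^{-9/(d-1)}\ge1-O(\frac{\log n}d)$. Substituting in
(\ref{fin}) proves the theorem. \finito

\section{Conclusion}\label{conc}

Three questions are left open.
\begin{itemize}
\item Bazzi \cite{Baz17} asked whether there are linear codes with $d\to\infty$,
$d=o(n)$ and covering radius $\frac n2-O(\sqrt{dn})$. We have not settled this. As
$\delta\to0$, we have $\frac12-\rho^*(\delta)\sim\sqrt{\delta/2}$, so our gain over
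Theorem~\ref{tiet} is of second order there. By Theorem~\ref{tight}, even a better
leading constant in this limit would need more than Delsarte's inequalities and
domination.
\item Theorem~\ref{sub} gives no improvement when $d=o(\sqrt{n\log n})$. Can
Tiet\"av\"ainen's bound be improved for linear codes in that range, for instance for a
large constant $d$?
\item The objects that attain $\rho^*$ and $r^*$ in Section~\ref{together} are only
formal. Which further constraints on actual codes, if any, exclude them?
\end{itemize}

\end{document}
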